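# The Sliding Scale Conjecture under subexponential reductions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Sliding Scale Conjecture predicts that constraint satisfaction problems of constant arity are NP-hard to approximate within a fixed power of the instance size. We prove this hardness, with arity 12 and perfect completeness, under deterministic reductions running in time $2^{n^\delta}$, for every $\delta>0$. Polynomial-factor inapproximability therefore follows from $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$. The main new tool is a ten-query test that commits to a long vector and opens linear functions of it, with error exponentially small in both the randomness and the number of bits read.

## 1. Introduction

A *$k$-CSP instance* $\Psi$ consists of variables over a finite alphabet and a list of constraints, each a predicate of at most $k$ variables. Its value $\operatorname{val}(\Psi)$ is the largest fraction of constraints satisfied by one assignment. Its *size* is its length when the predicates are written as truth tables. In particular, the size bounds the alphabet.

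Dinur and Meir [DMe10] construct two-query PCPs with error $\varepsilon$ and alphabet size $2^{\mathrm{poly}(1/\varepsilon)}$. They observe that their method cannot beat this exponential relation. The goal they point to is the polynomial relation of the Sliding Scale Conjecture of Bellare, Goldwasser, Lund and Russell [BGLR93]. Its central open case is polynomially small error:

> **(SSC)** For some constants $k$ and $\gamma>0$, it is NP-hard to distinguish satisfiable $k$-CSP instances of size $N$ from instances of value at most $N^{-\gamma}$.

### Previous results

- Dinur, Fischer, Kindler, Raz and Safra [DFKRS11], building on [RS97, AS03], proved NP-hardness for constant arity with gap $2^{(\log N)^{1-\delta}}$. The arity grows as $\delta\to0$.
- Dinur, Harsha and Kindler [DHK15] obtained a polynomial gap, but with arity $(\log\log N)^{O(1)}$.
- Using subexponential reductions, Dinur [D16] obtained, for arity two, the gap $N^{1/(\log\log\log N)^{O(1)}}$ under the Exponential Time Hypothesis (ETH), and any gap $N^{o(1)}$ under Gap-ETH. Dinur and Manurangsi [DMa18] discuss these bounds and stress that they give no fixed exponent. Their own gap is polynomial in the number of variables but not in the alphabet size.
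- Polynomial-factor NP-hardness was recently proved for the nearest codeword and closest vector problems (see [Gao26]). Those problems have constraints of unbounded arity.

To my knowledge, no gap $N^{\Omega(1)}$ was known for constant arity under any standard worst-case assumption.

### New results

**Theorem 1.** For every $\delta>0$ there is a constant $C$ with the following property. Given a Boolean circuit of size $n$ and an integer $\lambda\ge n^\delta$, one can compute in deterministic time $2^{C\lambda^2}$ a 12-CSP instance of size at most $2^{C\lambda}$. Its value is $1$ if the circuit is satisfiable, and at most $2^{-\lambda}$ otherwise.

Write $\mathrm{SUBEXP}=\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$.

**Corollary 2.** Unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$, there is $\gamma>0$ such that no polynomial-time algorithm distinguishes satisfiable 12-CSP instances of size $N$ from instances of value at most $N^{-\gamma}$.

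*Proof.* Suppose there is such an algorithm for every $\gamma$. Given $\delta$, take $\lambda=\lceil n^\delta\rceil$ and $\gamma=1/C$. This solves Circuit-SAT in time $2^{O(n^{2\delta})}$, and $\delta$ is arbitrary. ∎

This assumption is much weaker than ETH. It is unaffected by the recently announced refutation of ETH [O26], which does not save a fixed power of $n$ in the exponent.

Any polynomial-time reduction from the gap problem in (SSC) can be composed with Theorem 1. An example is the reduction of Chuzhoy and Khanna [CK09], which derives polynomial-factor hardness of directed multicut and directed sparsest cut. Randomized reductions need the randomized form of the assumption.

Theorem 1 is the case of a single constraint with $k=0$ in the following theorem.

**Theorem 3 (alphabet reduction).** For all $\delta>0$ and $k\ge0$ there is a constant $C$ with the following property. Let $\Psi$ be a $k$-CSP instance over $\{0,1\}^\ell$ whose constraints are nondeterministic circuits of size at most $n$, counting inputs. Let $\lambda\ge n^\delta$. One can compute a $(k+12)$-CSP instance $\Psi'$, with alphabet size at most $2^{C\lambda}$ and at most $2^{C\lambda}$ times as many constraints, such that $\Psi'$ is satisfiable if $\Psi$ is, and
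$$\operatorname{val}(\Psi')\le 2^{-\lambda}+2^{C\lambda}\operatorname{val}(\Psi).$$
Up to a factor polynomial in the input length, this takes deterministic time $2^{C\lambda^2}$, or randomized time $2^{C\lambda}$ with failure probability $o(1)$ as $\lambda\to\infty$.

Taking $\lambda$ to be a small multiple of $\log n$ gives a second consequence. Compare the conditional route to (SSC) in [Mos17].

**Corollary 4.** Suppose NP has constant-query PCPs with logarithmic randomness, perfect completeness and polynomially small error, whose answer lengths and decision circuit sizes are $\mathrm{polylog}\,n$. Then (SSC) holds under randomized polynomial-time reductions.

**What is not proved.** (SSC) itself asks for a polynomial-time reduction and remains open. So does the analogue of Corollary 2 for arity two. The exponent $\gamma$ obtained here is very small.

### Outline

By the polynomial Freiman–Ruzsa theorem, a constant number of queries can force a table to behave like a binary matrix, up to errors of small linear rank. We therefore look for a constant number of matrix equations that verify linear claims about a long vector, even when they hold only up to such errors.

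Section 3 finds these equations over a large field. Sections 4 and 5 transfer them to $\mathbb F_2$ by forcing the prover to supply many copies of one matrix. The copies enlarge the test, but one opening returns many field elements, which compensates. Section 6 builds the ten-query test. Section 7 composes it with a standard algebraic verifier.

Logarithms are in base 2. Auxiliary notation is local to each section.

## 2. Cited tools

**Theorem A** (Gowers–Green–Manners–Tao [GGMT25], combined with Balog–Szemerédi–Gowers [TV06]). There is a constant $c$ with the following property. Let $\Gamma$ be a subset of an $\mathbb F_2$-vector space with $|\Gamma|\le T$. Suppose $a_1+a_2=a_3+a_4$ has at least $\eta T^3$ solutions in $\Gamma$, where $\eta\le1/2$. Then some coset of a subspace of size at most $T$ contains at least $\eta^cT$ points of $\Gamma$.

Indeed, Balog–Szemerédi–Gowers gives a subset of size at least $\eta^{O(1)}T$ with doubling constant $\eta^{-O(1)}$. By [GGMT25], this subset is covered by $\eta^{-O(1)}$ cosets of a subspace no larger than itself.

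**Theorem B** (Bourgain–Yehudayoff [BY13]). There are constants $d$ and $c>0$ such that, for every large $Q$, there are $d$ strictly increasing partial maps $\psi_j:[Q]\to[Q]$ with $|\bigcup_j\psi_j(S)|\ge(1+c)|S|$ whenever $|S|\le Q/2$.

Call a family of strictly increasing partial maps *$\eta$-hitting* if, for all $S,S'\subseteq[Q]$ of size at least $\eta Q$, some member sends a point of $S$ into $S'$. Such families exist with size depending only on $\eta$. To see this, add the identity to the $\psi_j$. Compositions of a fixed length $O(\log(1/\eta))$ then send any set of size at least $\eta Q$ onto more than $Q/2$ points. Take all maps $g_1^{-1}g_2$, where $g_1,g_2$ are such compositions. Exhaustive search finds the $\psi_j$ in time $2^{O(Q)}$.

**Theorem C** (line–point test [AS03]; this form follows from [HKSS24]). There is a constant $c$ with the following property. Let $\varepsilon\le1/2$ and $d\ge1$, and let $\mathbb L$ be a finite field with $|\mathbb L|\ge(d/\varepsilon)^c$. Assign a polynomial of degree at most $d$ to each line of $\mathbb L^r$. Suppose $f:\mathbb L^r\to\mathbb L$ agrees with the polynomial of a random line, at a random point of that line, with probability at least $\varepsilon$. Then $f$ agrees with some polynomial of total degree at most $d$ on at least an $\varepsilon^c$ fraction of the points.

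We also use the following Johnson bound.

**Lemma 5.** A family of sets of density at least $\mu$, whose pairwise intersections have density at most $\mu^2/4$, has at most $2/\mu$ members.

*Proof.* Otherwise take $\lceil2/\mu\rceil$ members, and put $x=\mu\lceil2/\mu\rceil\in[2,3]$. Their union has density at least $x-x^2/8>1$. ∎

## 3. Matrix equations that open a commitment

Let $F$ be a finite field. An *$(N,k,\varepsilon)$-scheme for $F^K$*, over a field $\Bbbk$, consists of the following data.

- A map $\operatorname{Com}(M)=A_*MB_*$ on $N\times N$ matrices $M$ over $\Bbbk$.
- For each $V\in F^{K\times K}$ and $b\in F^K$, a system $\mathcal S(V,b)$ of equations of the form $\sum_jA_jMB_j=C$. It has at most $k$ terms $A_jMB_j$ in total, and the matrices $A_j,B_j$ do not depend on $b$.

All matrices are $N\times N$, with smaller ones padded by zeros. An *$r$-solution* satisfies each equation up to an error of rank at most $r$. We require two properties.

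**Completeness.** For each $a\in F^K$ there is a matrix $L_a$ such that, for every $V$, the system $\mathcal S(V,Va)$ has an exact solution with $\operatorname{Com}(M)=L_a$.

**Binding.** For each matrix $L$ there is $a\in F^K$, *the vector bound to $L$*, with the following property. Whenever $\mathcal S(V,b)$ has an $\varepsilon N$-solution with $\operatorname{rk}(\operatorname{Com}(M)-L)\le\varepsilon N$, we have $b=Va$.

**Proposition 6.** For large $t$, put $q=2^{8t}$, $m=2^{4t}-1$, $K=2^t-1$ and $F=\mathbb F_{q^m}$. There is a $(4m,105,1/4000)$-scheme for $F^K$ over $\mathbb F_q$.

The rest of this section proves the proposition. The encoding is of Gabidulin type [Gab85]. The determinant argument in §3.3 follows the folded Wronskian method [FS12, GK16].

### 3.1 The equations

Let $\omega$ generate $\mathbb F_q^*$. Let $\theta^m=\omega$, and put $\gamma=\omega^{(q-1)/m}$, which has order $m$. Write $\sigma(f)=f^q$. Since $\sigma(\theta)=\gamma\theta$, the element $\theta$ has $m$ conjugates, and $F=\mathbb F_q(\theta)$.

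Put $D_1=2^t-1=K$, $D_2=2^t+1$ and $D=D_1D_2$. Then $D_1$ and $D_2$ are coprime, $D\mid m$, and $D<\sqrt m$. The element $\alpha_i=\theta^{m/D_i}$ is fixed by $\sigma^u$ exactly when $D_i\mid u$.

A *series* is a formal sum $\ell=\sum_{u\in\mathbb Z}\ell_u\tau^u$ with $\ell_u\in F$. Series can be multiplied on either side by finite sums, using the rule $\tau f=\sigma(f)\tau$. The series with finitely many negative terms form a division ring $F((\tau))$. For a polynomial $R\in\mathbb F_q[x,y]$, define
$$\langle R\rangle=\sum_{u\in\mathbb Z}R(\theta,\gamma^u\theta)\,\tau^u .$$
With $\Omega=\sum_u\tau^u$, we have $\langle f(x)g(y)\rangle=f(\theta)\,\Omega\,g(\theta)$.

We identify a bivariate polynomial with its coefficient matrix. By interpolation in $y$, the map $\langle\cdot\rangle$ is a bijection from $m\times m$ matrices onto the $m$-periodic series.

For $\alpha,f,g,v\in F$ we have $\alpha(f\Omega g)v\tau^u=(\alpha f)\,\Omega\,\sigma^{-u}(gv)$. Hence, for a finite sum $W$, the matrix of $\alpha\langle R\rangle W$ has the form $ARB$ for fixed matrices $A,B$. Equations between such series are therefore matrix equations of the allowed kind. An error of rank at most $r$ is a series $\sum_{i=1}^rf_i\Omega g_i$.

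Put $w=\lfloor m/10\rfloor$. Choose a multiple $u_0$ of $D$ with $|u_0-m/2|\le D$. Choose $\beta_1,\dots,\beta_{50}$ in distinct cosets of $\langle\gamma\rangle$ in $\mathbb F_q^*$; there are $m+2$ cosets. For $V=(v_{ji})_{0\le i,j<K}$, set
$$W=\sum_{i,j}\tau^{-u_0-iD_1}\,v_{ji}\,\tau^{u_0+jD_2}.$$
Its exponents lie in $[-D,D]$. Let $C_b$ be the $m$-periodic series with coefficient $b_j$ at $u_0+jD_2$ for $0\le j<K$, and zero at all other residues.

The unknown $M$ has two diagonal $2m\times2m$ blocks $R$ and $P$, which we view as polynomials. We set $\operatorname{Com}(M)=R$. The system $\mathcal S(V,b)$ is:

- **(E1)** $R$ and $P$ vanish on each of the 50 grids $\{\beta_l\gamma^i:|i|\le2w\}^2$.
- **(E2)** $\alpha_1\langle R\rangle-\langle R\rangle\alpha_1=0$.
- **(E3)** $\langle R\rangle W-\alpha_2\langle P\rangle+\langle P\rangle\alpha_2=C_b$.

Each grid condition is one term, with Vandermonde matrices on both sides. So there are 105 terms.

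If a series $\ell$ is supported on multiples of $D_1$, then
$$(\ell W)_{u_0+jD_2}=\sum_{i=0}^{K-1}v_{ji}\,\ell_{u_0+iD_1}\qquad(0\le j<K).\tag{1}$$
Indeed, the term of $\ell$ at $u_0+i'D_1$, multiplied by the $(i,j')$ term of $W$, has exponent
$$u_0+(i'-i)D_1+j'D_2.\tag{2}$$
This equals $u_0+jD_2$ only if $D_1\mid j-j'$, which forces $j'=j$ and then $i'=i$.

### 3.2 Completeness

Let $\ell$ be the $m$-periodic series with coefficient $a_i$ at $u_0+iD_1$ for $0\le i<K$, and zero at all other residues.

The exponent (2) is divisible by $D_2$ only if $i'\equiv i\pmod{D_2}$. For a nonzero term of $\ell$, the index $i'$ lies in $[0,K)$ modulo $m/D_1$, and $D_2$ divides $m/D_1$. Hence $i'\equiv i\pmod{m/D_1}$, and the exponent is $u_0+j'D_2$ modulo $m$. By (1) and periodicity, $\ell W-C_{Va}$ therefore vanishes at all multiples of $D_2$.

Define $p_u=(\ell W-C_{Va})_u/(\alpha_2-\sigma^u\alpha_2)$ when $D_2\nmid u$, and $p_u=0$ otherwise. The periodic series $\ell$ and $p$ then satisfy (E2) and (E3). Both are supported within $3D$ of $m/2$ modulo $m$, so both vanish for $|u|\le4w$.

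Any $m$-periodic series is the series of a polynomial
$$\sum_{u\bmod m}c_u(x)\prod_{u'\not\equiv u}(y-\gamma^{u'}x),\qquad\deg c_u<m,$$
where the product runs over the other residues modulo $m$. Here $c_u=0$ whenever the $u$-th coefficient of the series is zero. This polynomial has individual degrees below $2m$.

Choose $R$ and $P$ in this way for $\ell$ and $p$. They vanish on the lines $y=\gamma^ux$ with $|u|\le4w$, and these lines cover the grids. So (E1) holds. Finally, $R$ depends only on $a$.

### 3.3 Binding

We define a decoding map that removes low-rank errors and respects the equations.

For $d\le w/2$, call a series $\ell$ *$d$-tame* if some nonzero $\Lambda=\sum_{i=0}^d\Lambda_i\tau^i$ satisfies $(\Lambda\ell)_u=0$ for all $|u|\le w-d$. We call $\Lambda$ a *witness*. Writing a superscript $+$ for the part with nonnegative exponents, define
$$\operatorname{Dec}\ell=\Lambda^{-1}(\Lambda\ell)^+\in F((\tau)).$$

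The following facts hold as long as all tameness parameters are at most $w/2$.

**(a) The witness does not matter.** Let $\Lambda,\Lambda'$ have degrees at most $d,d'$. A dimension count over $F$ gives nonzero $\Gamma,\Gamma'$, of degrees at most $d',d$, with $\Gamma\Lambda=\Gamma'\Lambda'$. If $\Lambda$ and $\Lambda'$ are both witnesses for $\ell$, then $\Lambda\ell$ and $\Lambda'\ell$ vanish for $|u|\le w/2$. Hence
$$\Gamma(\Lambda\ell)^+=(\Gamma\Lambda\ell)^+=\Gamma'(\Lambda'\ell)^+.$$
Now multiply on the left by $(\Gamma\Lambda)^{-1}$.

**(b) Additivity.** Suppose $\ell$ is $d$-tame and $\ell'$ is $d'$-tame. The common multiple of their witnesses from (a) is a $(d+d')$-witness for both. So $\ell+\ell'$ is $(d+d')$-tame, and $\operatorname{Dec}(\ell+\ell')=\operatorname{Dec}\ell+\operatorname{Dec}\ell'$.

**(c) Multiplication.** Let $\ell$ be $d$-tame. For $\alpha\in F^*$, the series $\alpha\ell$ is $d$-tame with witness $\Lambda\alpha^{-1}$, and $\operatorname{Dec}(\alpha\ell)=\alpha\operatorname{Dec}\ell$. If $W'$ has exponents in $[-e,e]$, then $\ell W'$ is $(d+e)$-tame with witness $\Lambda$. Also $\operatorname{Dec}(\ell W')=(\operatorname{Dec}\ell)W'$, because $\Lambda\ell$ vanishes on $[-e,e]$.

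**(d) Low rank.** A series $\sum_{i=1}^rf_i\Omega g_i$ is $r$-tame and decodes to $0$. Indeed, choose $\Lambda\ne0$ with $\sum_{j=0}^r\Lambda_j\sigma^j(f_i)=0$ for every $i$. These are $r$ linear equations in $r+1$ unknowns, and $\Lambda$ annihilates the series.

**(e)** The series $C_b$ is $0$-tame, and $\operatorname{Dec}C_b=C_b^+$.

Put $r=\lfloor m/1000\rfloor$.

**Claim.** Suppose $R$ has individual degrees below $2m$, and its matrix of values on each of the 50 grids has rank at most $r$. Then $\langle R\rangle$ is $2r$-tame.

*Proof.* Let $H(z)=(R(\gamma^iz,\gamma^jz))_{|i|,|j|\le w}$. A minor of order $2r+1$ has degree less than $4m(2r+1)$.

There are $50(2w+1)\ge8m$ distinct points $z=\beta_l\gamma^i$ with $|i|\le w$. At each of them $H(z)$ is a submatrix of a grid matrix, so it has rank at most $r$. The minor therefore vanishes there to order at least $r+1$. Since $8m(r+1)>4m(2r+1)$, the minor is identically zero.

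Thus $H(\theta)$ has rank at most $2r$ over $F$. Its $(i,j)$ entry is $(\tau^i\langle R\rangle)_j$. A linear dependence among rows $0,\dots,2r$ is the required witness. ∎

Now fix $L$. If no system has an $r$-solution with commitment within rank $r$ of $L$, any $a$ works. Otherwise fix one such solution, with block $R_0$. Put $\ell=\operatorname{Dec}\langle R_0\rangle$ and $a_i=\ell_{u_0+iD_1}$.

Let $(R,P)$ be an $r$-solution of any $\mathcal S(V,b)$, with $R$ within rank $r$ of $L$. By the claim, $\langle R\rangle$ and $\langle P\rangle$ are $2r$-tame. Since $\operatorname{rk}(R-R_0)\le2r$, facts (b) and (d) give $\operatorname{Dec}\langle R\rangle=\ell$.

Put $p=\operatorname{Dec}\langle P\rangle$. As $7r+D\le w/2$, we may apply $\operatorname{Dec}$ to (E2) and (E3). The errors disappear, leaving
$$\alpha_1\ell=\ell\alpha_1,\qquad \ell W-\alpha_2p+p\alpha_2=C_b^+ .$$
The first equation says that $\ell$ is supported on multiples of $D_1$. In the second, the terms involving $p$ cancel at multiples of $D_2$. Comparing coefficients at $u_0+jD_2$ and using (1) gives $b=Va$. This proves Proposition 6. ∎

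## 4. Forcing many copies of one matrix

All matrices in this section are over $\mathbb F_2$. We repeatedly use the following fact.

> **(T)** The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks.

### 4.1 A random code

**Lemma 7.** Let $n=200s$ and $c=3200$. Choose $A_0,\dots,A_c\in\mathbb F_2^{s\times n}$ and $B_0,\dots,B_c\in\mathbb F_2^{n\times s}$ uniformly and independently. With probability $1-o(1)$ as $s\to\infty$:

1. The map $X\mapsto(A_jXB_j)_{0\le j\le c}$ is onto.
2. Every subspace $U\subseteq\mathbb F_2^n$ of dimension at most $s/2$ satisfies $\frac1c\sum_{j=1}^c\dim(U\cap\ker A_j)\le\frac14\dim U$. The same holds with $B_j^{\mathsf T}$ in place of $A_j$.

*Proof.* For (2), fix $U$ of dimension $\rho$, where $1\le\rho\le s/2$. Then
$$\Pr[\dim(U\cap\ker A_j)\ge e]\le2^{\rho e-se}\le2^{-se/2}.$$
So the inequality fails for $U$ with probability at most $(\rho+1)^c2^{-400s\rho}$. There are at most $2^{200s\rho}$ such subspaces, and a union bound finishes the proof.

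If (1) fails, then $\sum_jA_j^{\mathsf T}Z_jB_j^{\mathsf T}=0$ for some nonzero tuple $(Z_j)$. Fix a tuple whose ranks sum to $\rho$, and put $\rho'=\min(\rho,n)$. The sum is distributed as $\sum_{i=1}^\rho u_iv_i^{\mathsf T}$, with independent uniform $u_i,v_i\in\mathbb F_2^n$.

The vectors $u_1,\dots,u_{\rho'}$ have rank below $\rho'/2$ with probability at most $2^{\rho'}2^{-n\rho'/4}$. Otherwise the sum vanishes with probability at most $2^{-n\rho'/2}$. For large $s$, the total is at most $2^{-40s\rho'}$.

For $\rho\le n$, take a union bound over the at most $((c+1)2^{2s})^\rho$ tuples. For $\rho>n$, the probability is at most $2^{-8000s^2}$, and there are only $2^{3201s^2}$ tuples in all. ∎

Fix such matrices. Passing from $X$ to $A_jXB_j$ lowers the rank by at most
$$\dim(\operatorname{im}X\cap\ker A_j)+\dim(\operatorname{im}X^{\mathsf T}\cap\ker B_j^{\mathsf T}).$$
Averaging over $j$ gives
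$$\operatorname{rk}X\le s/2\quad\Longrightarrow\quad\operatorname{rk}X\le2\max_{1\le j\le c}\operatorname{rk}(A_jXB_j).\tag{3}$$

### 4.2 Rank above a diagonal

Let $M$ have $Q\times Q$ blocks, and write $x_j$ for the $j$-th block of a vector $x$. For $u\ge1$ and $i\in[Q]$, define
$$P_u(M,i)=\{(Mx)_i:\ x_j=0\text{ for }j<i+u,\ \ (Mx)_j=0\text{ for }j<i\},$$
$$|M|_u=\sum_i\dim P_u(M,i).$$
Let $M^\sharp$ be the transpose of $M$, with the order of the block rows and block columns reversed.

**(S1)** *Restricting $x$ to a subspace $U$ of codimension $r$ lowers the sum defining $|M|_u$ by at most $r$. In particular, $|M|_u\le\operatorname{rk}M$.*

Let $Y_i$ be the space of vectors $x$ allowed in $P_u(M,i)$, and let $Y_i'=\{x\in Y_i:(Mx)_i=0\}$. Then $Y_i\supseteq Y_i'\supseteq Y_{i+1}$. The function $\nu(Y)=\dim Y-\dim(Y\cap U)$ is monotone in $Y$ and at most $r$. The loss at $i$ is $\nu(Y_i)-\nu(Y_i')$, so the losses sum to at most $r$. For the last assertion, take $U=\ker M$.

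**(S2)** $|M^\sharp|_u=|M|_u$.

Let $\rho(i,j)$ be the rank of the submatrix with block rows $\le i$ and block columns $\ge j$. Then $\dim P_u(M,i)=\rho(i,i+u)-\rho(i-1,i+u)$. Hence $|M|_u=r_u-r_{u+1}$, where $r_u=\sum_i\rho(i,i+u)$. Each $r_u$ is unchanged by $\sharp$.

**(S3)** *$M$ is within rank $|M|_1$ of a block lower triangular matrix.*

For each $j$, consider the vectors $x$ such that both $x$ and $Mx$ vanish in the blocks before $j$. Their $j$-th blocks form a subspace of codimension $\rho(j-1,j)-\rho(j-1,j+1)$. Choose such vectors whose $j$-th blocks are a basis of this subspace. Add vectors supported on block $j$ until the $j$-th blocks form a basis of the whole block.

Over all $j$, this gives a basis of the whole space, with $r_1-r_2=|M|_1$ added vectors. The map that equals $M$ on the chosen vectors and $0$ on the added ones is block lower triangular.

**(S4)** *Suppose the blocks are $n\times n$. Call $i$ heavy for $M$ if $\dim P_u(M,i)>s/2$. If $M$ and $M^\sharp$ have $h$ heavy indices in total, then*
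$$\max_{1\le j\le c}\operatorname{rk}\big((I\otimes A_j)M(I\otimes B_j)\big)\ge\tfrac12|M|_u-nh.$$

Write $A=I\otimes A_j$ and $B=I\otimes B_j$. By definition, $P_u(AM',i)\supseteq A_jP_u(M',i)$ for any $M'$, and $P_u(MB,i)\subseteq P_u(M,i)$. Together with (S2), these inclusions give
$$|AMB|_u\ge|MB|_u-\sum_i\dim\big(P_u(M,i)\cap\ker A_j\big),$$
$$|MB|_u=|B^{\mathsf T}M^\sharp|_u\ge|M|_u-\sum_i\dim\big(P_u(M^\sharp,i)\cap\ker B_j^{\mathsf T}\big).$$
Average over $j$. Use the bound $n$ at heavy indices and Lemma 7(2) at the others. Then apply (S1).

### 4.3 The copy lemma

The proof below transports leading terms along increasing maps, as Dvir and Shpilka [DS11] do for dimension expanders.

**Lemma 8.** For every $\varepsilon>0$ there are $\varepsilon'>0$ and $k$ such that, for every large $Q$, there is a set $\mathcal G$ of at most $k$ matrices in $\mathbb F_2^{Q\times Q}$ with the following property. Let $s,n,A_j,B_j$ be as in Lemma 7. Suppose $M\in\mathbb F_2^{Qn\times Qn}$ is an $\varepsilon'Qn$-solution of
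$$(I\otimes A_j)M(I\otimes B_j)=0\quad(1\le j\le c),\qquad M(G\otimes I)=(G\otimes I)M\quad(G\in\mathcal G).\tag{4}$$
Then $M=I\otimes X+T+E$, where $T$ is strictly block lower triangular and $\operatorname{rk}E\le\varepsilon Qn$.

*Proof.* Choose the parameters in this order.

- Put $\eta_1=\min(\varepsilon/7,1/3200)$, and let $\mathcal G_1$ be an $\eta_1$-hitting family of size at most $k_1$.
- Put $\eta=\eta_1^2/(29(c+k_1))$, and let $\mathcal G_0$ be an $\eta$-hitting family of size at most $k_0$.
- Put $t=\lceil4k_0/\eta\rceil$.

List $[Q]$ by residue classes modulo $t$, each class in increasing order. Let $\pi(i)$ be the $i$-th entry of the list. The permutation $\pi$ splits into $t$ increasing pieces. Each piece is defined on an interval and multiplies distances by $t$.

The matrix of a partial map $g$ sends $e_i$ to $e_{g(i)}$, or to $0$ if $g(i)$ is undefined. Let $\mathcal G$ consist of the matrices of the maps in $\mathcal G_1$, the matrices of all compositions $(\text{piece of }\pi)\circ g$ with $g\in\mathcal G_0$, and the images of all these under $\sharp$. Let $k$ bound its size, and put $\varepsilon'=\eta/(800k)$. We write $G$ for $G\otimes I$.

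**Step 1: $|M|_u\le14\eta Qn$ for every $u\ge1$.**

This is trivial for $u\ge Q$. Let $u<Q$, and assume the bound for $2u$. We show that $M$ has fewer than $3\eta Q$ heavy indices at offset $u$. First discard two kinds of indices.

- Discard $i$ if, for some $g\in\mathcal G_0$ defined at $i$, the interval $[i,i+u)$ contains fewer than $2u/t$ points of $\operatorname{dom}g$. In any interval of length $u$, one map $g$ discards fewer than $2u/t$ indices, as one sees by considering the first of them. So at most $4k_0Q/t\le\eta Q$ indices are discarded.
- Discard $i$ if, for some $G\in\mathcal G$, restricting $x$ to $\ker(MG-GM)$ lowers $\dim P_u(M,i)$ by more than $s/4$. By (S1), this discards at most $k\varepsilon'Qn/(s/4)=\eta Q$ indices.

By the bound for $2u$, the set $S'=\{i:\dim P_{2u}(M,\pi(i))\le s/4\}$ has size at least $(1-11200\eta)Q\ge\eta Q$.

Suppose there are at least $3\eta Q$ heavy indices. Since $\mathcal G_0$ is $\eta$-hitting, there are an undiscarded heavy index $i$ and a map $g\in\mathcal G_0$ with $g(i)\in S'$. Let $\psi$ be $g$ followed by the piece of $\pi$ defined at $g(i)$, and let $G$ be its matrix. Every $j\ge i+u$ in $\operatorname{dom}\psi$ satisfies $g(j)-g(i)\ge2u/t$, and hence $\psi(j)\ge\psi(i)+2u$.

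Take $x\in\ker(MG-GM)$ that is allowed in $P_u(M,i)$. Then $Gx$ vanishes before block $\psi(i)+2u$. Also $MGx=GMx$ vanishes before block $\psi(i)$, and equals $(Mx)_i$ in that block. Thus $P_{2u}(M,\psi(i))$ contains a space of dimension greater than $s/2-s/4$. This contradicts $g(i)\in S'$.

The same argument applies to $M^\sharp$, by (S2) and the closure of $\mathcal G$ under $\sharp$. Now (S4) gives $|M|_u\le2\varepsilon'Qn+12\eta Qn\le14\eta Qn$.

**Step 2: the diagonal blocks are nearly equal.**

By (S3), $M$ is within rank $14\eta Qn$ of a block lower triangular matrix $T'$. This matrix is a $29\eta Qn$-solution of (4). Let $X_i$ be its diagonal blocks. For $1\le j\le c$ and $g\in\mathcal G_1$, fact (T) gives
$$\sum_i\operatorname{rk}(A_jX_iB_j)\le29\eta Qn,\qquad\sum_{i\in\operatorname{dom}g}\operatorname{rk}(X_{g(i)}-X_i)\le29\eta Qn .$$
For the second bound, note that $(T'_{g(i),g(i')}-T'_{i,i'})_{i,i'\in\operatorname{dom}g}$ is a block triangular submatrix of $T'G-GT'$.

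Call $i$ *good* if all its summands in these sums are at most $\eta_1n$. By the choice of $\eta$, at most $\eta_1Q$ indices are not good.

For good $i,i'$, implication (3) shows that $\operatorname{rk}(X_i-X_{i'})$ is either at most $4\eta_1n$ or greater than $s/2$. Since $8\eta_1n\le s/2$, the first alternative is an equivalence relation on good indices.

No map in $\mathcal G_1$ joins two different classes. So the classes cannot be split into two groups that each contain at least $\eta_1Q$ indices. Such a split would exist if all classes were smaller than $\eta_1Q$. Hence one class has size at least $\eta_1Q$, and it must then contain all but $2\eta_1Q$ of the indices.

Let $X$ be a block from this class. Then $\sum_i\operatorname{rk}(X_i-X)\le6\eta_1Qn$. Replacing every diagonal block of $T'$ by $X$ brings the total error to at most $7\eta_1Qn\le\varepsilon Qn$. ∎

## 5. A scheme over $\mathbb F_2$

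The next lemma is a version of known results on almost invariant subspaces (see [KP]). Its ranks and dimensions are over $\mathbb F_2$.

**Lemma 9.** Let $\Gamma$ be a subgroup of $\mathbb F_q^*$ that spans $\mathbb F_q$ over $\mathbb F_2$. Let $Y$ be an $\mathbb F_2$-linear map from $\mathbb F_q^d$ to itself. If $\operatorname{rk}(\zeta Y-Y\zeta)$ has average at most $r$ over $\zeta\in\Gamma$, then $Y$ is within rank $2r$ of an $\mathbb F_q$-linear map.

*Proof.* Let $U$ be the graph of $Y$. For $\mathbb F_2$-subspaces, put
$$\Delta(W,W')=\dim W+\dim W'-2\dim(W\cap W').$$
Let $\varphi(W)$ be the average of $\Delta(W,\zeta U)$ over $\zeta\in\Gamma$. Then $\varphi(U)\le2r$.

Since $(W+W')\cap\zeta U$ contains $(W\cap\zeta U)+(W'\cap\zeta U)$, we have
$$\varphi(W+W')+\varphi(W\cap W')\le\varphi(W)+\varphi(W').$$
So the sum $W$ of all minimizers of $\varphi$ is a minimizer. It is $\Gamma$-invariant, hence an $\mathbb F_q$-subspace, and $\Delta(W,U)=\varphi(W)\le2r$.

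The space $W_0=W\cap(0\oplus\mathbb F_q^d)$ meets $U$ trivially, so $\dim W_0\le\dim W-\dim(W\cap U)$. Let $W'$ be an $\mathbb F_q$-complement of $W_0$ in $W$. It lies in the graph of some $\mathbb F_q$-linear map, and
$$\dim(W'\cap U)\ge2\dim(W\cap U)-\dim W\ge\dim U-2r.$$
That map agrees with $Y$ on a subspace of codimension at most $2r$. ∎

**Proposition 10.** There are absolute constants $k$ and $\varepsilon>0$ with the following property. For every large $\lambda$ there is an $(N,k,\varepsilon)$-scheme over $\mathbb F_2$ for some $F^K$, where $F$ has characteristic 2 and
$$\lambda\le N\le2\lambda,\qquad\lambda^{1-o(1)}\le\log|F|\le\lambda,\qquad K=\lambda^{1/4-o(1)}.$$

*Proof.* **Parameters.** For an integer $h$, apply Proposition 6 with $t=h(h+1)$. Let $\Gamma$ be generated by the multiplicative groups of the subfields of orders $2^{8h}$ and $2^{8(h+1)}$. These subfields generate $\mathbb F_q$, so $\Gamma$ spans $\mathbb F_q$. Also $|\Gamma|\le2^{16h+8}$.

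View $4m\times4m$ matrices over $\mathbb F_q$ as binary $s\times s$ matrices, where $s=32tm$. Put $n=200s$. Take the largest $h$ with $n|\Gamma|\le\lambda$. Both $\log(n|\Gamma|)$ and $\log m$ equal $4h^2+O(h)$, so $m=\lambda^{1-o(1)}$. This gives the stated bounds on $F$ and $K$. Choose a multiple $Q$ of $|\Gamma|$ with $N=Qn\in[\lambda,2\lambda]$.

**The system.** Apply Lemma 8 with a small absolute constant $\varepsilon_1$, obtaining $\varepsilon'$ and $\mathcal G$. For an unknown $N\times N$ matrix $M$, write $\widetilde Y=(I\otimes A_0)M(I\otimes B_0)$. Let $Z$ be the block diagonal matrix whose $Q$ blocks are multiplications by elements of $\Gamma$, each element occurring equally often. The new system consists of:

- the equations (4);
- the equation $Z\widetilde Y=\widetilde YZ$;
- the equation $\sum_j(I\otimes A_j')\widetilde Y(I\otimes B_j')=I\otimes C$, for each equation $\sum_jA_j'YB_j'=C$ of the old system.

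The commitment is $(I\otimes A_*)\widetilde Y(I\otimes B_*)$. The number of terms is bounded by an absolute constant.

**Completeness.** Given an exact old solution $Y$, Lemma 7(1) provides $X$ with $A_0XB_0=Y$ and $A_jXB_j=0$ for $j\ge1$. Then $M=I\otimes X$ solves the new system, with commitment $I\otimes L_a$.

**Binding.** Put $\varepsilon=\min(\varepsilon_1,\varepsilon')$. The implied constants below do not depend on $\varepsilon_1$.

Let $M$ be an $\varepsilon N$-solution. By Lemma 8, $\widetilde Y$ is the sum of a matrix $I\otimes Y$, a strictly block lower triangular matrix, and a matrix of rank at most $\varepsilon_1N$. Substitute this into the last two kinds of equations, and apply (T). It follows that $Y$ satisfies the old equations up to binary rank $O(\varepsilon_1n)$, and that $\operatorname{rk}(\zeta Y-Y\zeta)$ has average $O(\varepsilon_1n)$.

Lemma 9 gives an $\mathbb F_q$-linear $Y_M$ within binary rank $O(\varepsilon_1n)$ of $Y$. The rank of an $\mathbb F_q$-linear map over $\mathbb F_q$ is its binary rank divided by $8t$. So $Y_M$ is an $O(\varepsilon_1m)$-solution of the old system.

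Suppose $M$ and $M'$ are $\varepsilon N$-solutions, possibly of different systems, whose commitments are within rank $\varepsilon N$ of the same $L$. Apply (T) to the difference of their commitments. This shows that the old commitments of $Y_M$ and $Y_{M'}$ differ in $\mathbb F_q$-rank $O(\varepsilon_1m)$.

Given $L$, fix one such $M$ if any exists. Bind to $L$ the vector that Proposition 6 binds to the commitment of $Y_M$. For small enough $\varepsilon_1$, the binding property of Proposition 6 applies to every $Y_{M'}$. ∎

## 6. The ten-query test

The link between linearity testing and Theorem A goes back to Samorodnitsky [Sam07]. We need it in list form.

**Lemma 11.** For every $g:\mathbb F_2^d\to\mathbb F_2^d$ and $\eta\le1/2$, there is a list of at most $\eta^{-O(1)}$ affine maps such that
$$\Pr_{y,z}\big[g(y)+g(z)=g(y+z)\text{ and }y\text{ is unexplained}\big]\le\eta .$$
Here $y$ is *explained* if some map in the list agrees with $g$ at $y$.

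*Proof.* Build the list greedily. Put $T=2^d$. Let $\Gamma$ be the graph of $g$, and let $\Gamma_1$ be its part over the currently unexplained points. Write $E(A,B)$ for the number of solutions of $a+b=a'+b'$ with $a,a'\in A$ and $b,b'\in B$.

If the bound fails, at least $\eta T^2$ pairs in $\Gamma_1\times\Gamma$ have their sum in $\Gamma$. Two applications of Cauchy–Schwarz give
$$\eta^4T^6\le E(\Gamma_1,\Gamma)^2\le E(\Gamma_1,\Gamma_1)\,E(\Gamma,\Gamma)\le E(\Gamma_1,\Gamma_1)\,T^3 .$$
By Theorem A, a coset of a subspace $H$ with $|H|\le T$ contains at least $\mu T$ points of $\Gamma_1$, where $\mu=\eta^{O(1)}$.

These points have distinct first coordinates. So the projection of $H$ to the first coordinate has a kernel of size at most $1/\mu$. The coset is therefore covered by at most $1/\mu$ graphs of affine maps. One of these maps explains at least $\mu^2T$ new points, and we add it to the list. The process stops within $\mu^{-2}$ steps. ∎

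**Proposition 12.** There is an absolute constant $\kappa>0$ with the following property. For large $\lambda$, let $F$ and $K$ be as in Proposition 10. There is a verifier that, on input $(V,b)$, uses $O(\lambda)$ random bits, makes one query to a table $f$, and makes nine queries to a table $g$. Both tables map $O(\lambda)$ bits to $O(\lambda)$ bits. The queries are nonadaptive and do not depend on $b$. Moreover:

1. For each $a\in F^K$ there is a table $f_a$ such that, for every $V$, some $g$ makes the verifier always accept $(V,Va)$.
2. For each $f$ there is a list $\mathcal A(f)\subseteq F^K$ of size at most $2^\lambda$ with the following property. If $b\ne Va$ for all $a\in\mathcal A(f)$, then for every $g$ the verifier accepts $(V,b)$ with probability less than $2^{-\kappa\lambda}$.

*Proof.* Use the scheme of Proposition 10. Number its terms $A_jMB_j$ for $j=1,\dots,k$, where term 1 is the commitment. By adding zero terms, we may take $k\ge2$ to be an absolute constant.

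On $\mathbb F_2^{kN}$, let $G_1=(I+e_1e_2^{\mathsf T})\otimes I_N$, and let $G_2$ shift the $k$ blocks cyclically. Both maps are invertible.

The verifier picks uniform $x,z\in\mathbb F_2^{kN}$ and $\xi\in\mathbb F_2^N$, and sets
$$y_0=x,\qquad y_1=G_1x,\qquad y_2=G_2x,\qquad y_3=x+(B_1\xi,\dots,B_k\xi).$$
It reads $f(\xi)$, $g(z)$, and the eight values $g(y_i)$ and $g(y_i+z)$. Write $(w_1,\dots,w_k)=g(y_3)+g(y_0)$. The verifier checks:

- **(C1)** $g(y_i)+g(z)=g(y_i+z)$ for $0\le i\le3$.
- **(C2)** $g(y_i)=G_i\,g(y_0)$ for $i=1,2$.
- **(C3)** $A_1w_1=f(\xi)$, and $\sum_jA_jw_j=C\xi$ for each equation $\sum_jA_jMB_j=C$ of $\mathcal S(V,b)$.

For completeness, let $f_a$ be the linear map $L_a$, and let $g=I_k\otimes M$ for an exact solution $M$ with commitment $L_a$.

For soundness, suppose the verifier accepts with probability at least $\omega=2^{-\kappa\lambda}$. Apply Lemma 11 with $\eta=\omega/24$. Each pair $(y_i,z)$ is uniform, and each check in (C1) is symmetric in its three points. So, with probability at least $\omega-12\eta=\omega/2$, the verifier accepts and all nine points are explained.

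We can therefore fix nine affine maps, one for each query to $g$, such that the following event $\mathcal E$ has probability at least $2^{-\rho}$: the verifier accepts, and each answer is given by its map. Here $\rho=\lceil c'\kappa\lambda\rceil$ for an absolute constant $c'$.

If an affine map vanishes on at least a $2^{-\rho}$ fraction of its domain, its linear part has rank at most $\rho$. We apply this to each check. Let $\mathbf M$ and $\mathbf M_i$ be the linear parts of the maps used at $z$ and $y_i$.

Check (C1) gives $\operatorname{rk}(\mathbf M_i-\mathbf M)\le2\rho$. Check (C2) then gives $\operatorname{rk}(\mathbf MG_i-G_i\mathbf M)\le5\rho$.

Every matrix $e_ie_j^{\mathsf T}\otimes I_N$ is a product of at most $2k+1$ factors $G_1-I$ and $G_2$. So it commutes with $\mathbf M$ up to rank $O(\rho)$. It follows that the off-diagonal blocks of $\mathbf M$, and the differences of its diagonal blocks, have rank $O(\rho)$. Thus $\mathbf M$ is within rank $O(\rho)$ of $I_k\otimes M$ for some $M$.

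Fix $x$ and $z$ so that $\mathcal E$ has probability at least $2^{-\rho}$ over $\xi$. On $\mathcal E$, each $w_j$ is an affine function of $\xi$ whose linear part is within rank $O(\rho)$ of $MB_j$. By (C3), $M$ is an $O(\rho)$-solution of $\mathcal S(V,b)$. Also, $f$ agrees on at least a $2^{-\rho}$ fraction of points with an affine map whose linear part is within rank $O(\rho)$ of $\operatorname{Com}(M)$.

It remains to define the list from $f$ alone. Consider the affine maps that agree with $f$ on at least a $2^{-\rho}$ fraction of points. Among them, take a maximal family whose linear parts have pairwise rank distance at least $2\rho+2$. By Lemma 5, it has at most $2^{\rho+1}$ members. Let $\mathcal A(f)$ consist of the vectors bound to their linear parts.

By maximality, $\operatorname{Com}(M)$ is within rank $O(\rho)$ of one of these linear parts. For small enough $\kappa$, all the $O(\rho)$ bounds are at most $\varepsilon N$, and $2^{\rho+1}\le2^\lambda$. Binding now gives $b=Va$ for some $a\in\mathcal A(f)$. ∎

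## 7. Proof of Theorem 3

The outer verifier is the standard manifold-versus-point construction, with the vanishing test of [BS08]. Constants in this section may depend on $k$ and $\delta$. We may assume that $\lambda$ is large. By adding dummy variables, we may also assume that each constraint has exactly $k$ distinct variables.

### 7.1 Arithmetization

Let $F$ and $K$ be as in Proposition 12. Let $\mathbb L$ be the extension of $F$ of degree $\lceil C_1\lambda/\log|F|\rceil=\lambda^{o(1)}$, for a large constant $C_1$. Then $C_1\lambda\le\log|\mathbb L|\le(C_1+1)\lambda$.

Write each constraint $e$ as $O(n)$ NAND equations $\chi(z)=1+\chi(x)\chi(y)$ in $O(n)$ Boolean unknowns, which include its $k\ell$ input bits. An output bit $b$ is forced to be 1 by the equation $b=1+bb'$, with a new unknown $b'$.

Fix $H\subseteq\mathbb L$ of size $h=\lceil\lambda^{1/(6(k+6))}\rceil$, and distinct $\eta_0,\dots,\eta_k\in H$. Since $n\le\lambda^{1/\delta}$, there is a constant $r$ such that the unknowns fit into $H^r$ as follows.

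- The bits of the $j$-th argument occupy the first $\ell$ points of the slice $\{\eta_j\}\times H^{r-1}$.
- The other unknowns lie in the slice of $\eta_0$.
- In an honest assignment, unused points get the value $0$.

Let $G_e$ interpolate the indicator of the NAND triples on $H^{3r}$, and let $\chi$ interpolate a satisfying assignment on $H^r$. Both interpolants have individual degrees below $h$. Put $Z(X)=\prod_{\eta\in H}(X-\eta)$. Polynomial division gives the following identities in $v=(x,y,z)\in\mathbb L^{3r}$:
$$\chi(x)^2+\chi(x)=\sum_{i=1}^{3r}Z(v_i)R_i(v),\qquad G_e(v)\big(\chi(z)+1+\chi(x)\chi(y)\big)=\sum_{i=1}^{3r}Z(v_i)R_i'(v).\tag{5}$$
All these polynomials have total degree at most $d=5rh$. Bundle them as
$$P=(P_0,R_1,\dots,R_{3r},R_1',\dots,R_{3r}'),\qquad P_0(x,y,z)=\chi(x).$$

Conversely, for any polynomial map $P:\mathbb L^{3r}\to\mathbb L^{6r+1}$ of degree at most $d$, define $\chi(x)=P_0(x,0,0)$. Call $P$ *valid for $e$* if (5) holds. In that case $\chi$ restricts to a satisfying Boolean assignment on $H^r$.

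### 7.2 The outer verifier

The verifier picks a random constraint $e$, with variables $i_1,\dots,i_k$. It picks uniform $v=(x,y,z)$ and $w\in\mathbb L^{r-1}$, and defines
$$p_1=v,\quad p_2=(x,0,0),\quad p_3=(y,0,0),\quad p_4=(z,0,0),\quad p_{4+j}=((\eta_j,w),0,0)\ \ (1\le j\le k).$$
It picks two further uniform points $p_{k+5},p_{k+6}\in\mathbb L^{3r}$. Let $o$ denote all these choices, and put $\varphi_o(t)=\sum_it_ip_i$. Finally it picks a uniform $t\in\mathbb L^{k+6}$.

An outer proof consists of:

- a table $T_i:\mathbb L^{r-1}\to\mathbb L$ for each variable $i$;
- a table $\Pi_e:\mathbb L^{3r}\to\mathbb L^{6r+1}$ for each constraint $e$;
- a polynomial map $a_o:\mathbb L^{k+6}\to\mathbb L^{6r+1}$ of degree at most $d$ for each $o$.

The verifier treats the values of $a_o$ at the first $k+4$ unit vectors as claimed values of $P(p_1),\dots,P(p_{k+4})$. It checks:

- **(O1)** $a_o(t)=\Pi_e(\varphi_o(t))$.
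- **(O2)** The claimed values satisfy (5) at $v$.
- **(O3)** The claimed value of $P_0(p_{4+j})$ equals $T_{i_j}(w)$ for each $j$.

If $\Psi$ is satisfiable, let $T_i$ interpolate the value of variable $i$, padded with zeros. Let $\Pi_e$ be the honest map $P$ for $e$, and let $a_o=P\circ\varphi_o$. The verifier then always accepts.

**Lemma 13.** If $C_1$ is large enough, every outer proof is accepted with probability at most $2^{-2\lambda}+2^{O(\lambda)}\operatorname{val}(\Psi)$.

*Proof.* Put $\varepsilon=2^{-3\lambda}$ and $\mu=\varepsilon^c/2$, with $c$ from Theorem C. Put $B=(2/\mu)^{6r+1}$ and $\mu'=\varepsilon/B$. None of these depends on $C_1$, so we may assume $d/|\mathbb L|\le\mu'^2/4$. In particular, Theorem C applies.

Let $f$ be one coordinate of $\Pi_e$. List the polynomials of degree at most $d$ that agree with $f$ on at least a $\mu$ fraction of points. By Lemma 5 and the Schwartz–Zippel lemma, there are at most $2/\mu$ of them. Call a point *explained* if a listed polynomial agrees with $f$ there.

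Define $f'$ to be $f$ at unexplained points and $v_1^{d+1}$ at explained points. Every polynomial of degree at most $d$ agrees with $f'$ on less than a $\mu+(d+1)/|\mathbb L|\le\varepsilon^c$ fraction of points. By Theorem C, $f'$ passes the line–point test with probability less than $\varepsilon$. This holds for every choice of line polynomials, and so also for randomized choices.

Condition on $e,v,w$ and $t_1,\dots,t_{k+5}$, with $t_{k+5}\ne0$. Then $t_{k+6}\mapsto\varphi_o(t)$ has an independent uniform base point and direction. Unless the direction is zero, it parametrizes a uniform line, along which $a_o$ has degree at most $d$. Hence the probability that (O1) passes at a point unexplained for $f$ is at most $\varepsilon+2/|\mathbb L|$.

Let $\mathcal P_e$ be the product of the $6r+1$ lists, so $|\mathcal P_e|\le B$. If $P\in\mathcal P_e$ and $a_o\ne P\circ\varphi_o$, the two maps agree at $t$ with probability at most $d/|\mathbb L|$. Thus, except with probability $O(\varepsilon)$, acceptance implies that $a_o=P\circ\varphi_o$ for some $P\in\mathcal P_e$.

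Let $\mathcal T_i$ be the list of polynomials of degree at most $d$ that agree with $T_i$ on at least a $\mu'$ fraction of points. It has at most $2/\mu'$ members. For a fixed $P\in\mathcal P_e$:

- if $P$ is not valid, its values pass (O2) with probability at most $3d/|\mathbb L|$;
- if some slice $\chi(\eta_j,\cdot)$ is not in $\mathcal T_{i_j}$, its values pass (O3) with probability less than $\mu'$.

Take a union bound over $\mathcal P_e$. Except with probability $O(\varepsilon)\le2^{-2\lambda}$, acceptance implies that $e$ is satisfied by symbols read from members of $\mathcal T_{i_1},\dots,\mathcal T_{i_k}$.

Choose a random member of each nonempty list, and read an assignment from these members, using an arbitrary symbol where none is defined. Each such constraint $e$ is satisfied with probability at least $(\mu'/2)^k$. So the fraction of such constraints is at most $(2/\mu')^k\operatorname{val}(\Psi)$. ∎

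### 7.3 Composition

The map $a_o$ has $O(d^{k+6})=O(\lambda^{1/6})$ coefficients in $\mathbb L$, that is, at most $\lambda^{1/6+o(1)}$ coordinates over $F$. Since $K=\lambda^{1/4-o(1)}$, it can be padded to a vector in $F^K$. Conversely, every vector in $F^K$ defines such a map by ignoring the padding. The $k+5$ values that the outer verifier uses, padded with zeros, equal $V_ta_o$ for a matrix $V_t\in F^{K\times K}$.

The variables of $\Psi'$ are the entries of the following tables:

- the tables $T_i$ and $\Pi_e$;
- a table $S$, where $S(o)$ holds the $k+4$ claimed values;
- tables $f_o$ and $g_{o,t}$ for the verifier of Proposition 12.

The composed verifier picks $o$ and $t$. It reads the $k$ values $T_{i_j}(w)$ and the two values $S(o)$ and $\Pi_e(\varphi_o(t))$. It performs (O2) and (O3) on $S(o)$. It then runs the verifier of Proposition 12 with tables $f_o,g_{o,t}$ on the input $(V_t,b)$, where $b=(S(o),\Pi_e(\varphi_o(t)))$ is padded with zeros.

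This makes $k+12$ queries. They are nonadaptive, because the last ten do not depend on $b$. Every answer has $O(\lambda)$ bits, and the verifier uses $O(\lambda)$ random bits besides the choice of $e$. We give $\Psi'$ one constraint for each outcome of the randomness. Completeness is inherited from the two verifiers.

For soundness, fix an assignment to $\Psi'$. Unless $b=V_ta$ for some $a\in\mathcal A(f_o)$, the inner verifier accepts with probability less than $2^{-\kappa\lambda}$. If such an $a$ exists and (O2) and (O3) pass, then the outer verifier would accept with $a_o=a$.

Form an outer proof by choosing each $a_o$ at random from $\mathcal A(f_o)$, or arbitrarily if that list is empty. This list has size at most $2^\lambda$ and does not depend on $t$. Lemma 13 therefore gives
$$\operatorname{val}(\Psi')\le2^{-\kappa\lambda}+2^\lambda\big(2^{-2\lambda}+2^{O(\lambda)}\operatorname{val}(\Psi)\big).$$
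Running the construction with a suitable constant multiple of $\lambda$ gives the bound in Theorem 3.

It remains to check the running time. The fields and the monotone expanders can be found by exhaustive search in time $2^{O(\lambda)}$. The matrices of Lemma 7 have $O(\lambda^2)$ entries. They can be found and checked in time $2^{O(\lambda^2)}$, or sampled with failure probability $o(1)$. Given these objects, writing down $\Psi'$ takes time $2^{O(\lambda)}$ times a polynomial in the input length. This proves Theorem 3, and with it Theorem 1. ∎
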